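\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\eps}{\varepsilon}
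\newcommand{\Ls}{\Lambda^{\sharp}}
\newcommand{\Lf}{\Lambda^{\flat}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\title{Sums and pairwise products in the shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are arbitrarily large distinct integers $x,y$ for which $x$, $y$, $x+y$ and $xy$ all lie in the set $\PP-1$ of shifted primes. More generally, for every $k$ there are arbitrarily large distinct integers $x_1,\ldots,x_k$ whose non-empty subset sums and pairwise products all lie in $\PP-1$. These statements follow from a new case of Schinzel's hypothesis in several variables, which extends a theorem of Richter and Ter\"av\"ainen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\PP$ for the primes. Richter and Ter\"av\"ainen \cite[Theorem~1.3]{RT} proved that $\PP-1$ contains patterns consisting of $x$, $xy$ and any finite list of pairwise non-proportional forms $ax+by$ with $a,b\geq1$. Their patterns omit $y$. As they point out in \cite[Proposition~1.2]{RT}, including it runs into the parity problem, since one of $x,y,xy$ always has an even number of prime factors. We show that $y$ can be included.

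\begin{theorem}\label{thm:four}
There are arbitrarily large distinct integers $x,y$ such that $\{x,y,x+y,xy\}\subset\PP-1$.
\end{theorem}

The method allows any number of variables, many products at once, and arbitrary shifts.

\begin{definition}[Admissible systems]\label{def:adm}
Let $k\geq2$. A polynomial in $\Z[x_1,\ldots,x_k]$ is \emph{additive} if it equals $\psi(\bx)+b$ for a linear form $\psi$ involving at least two variables. It is \emph{multiplicative} if it equals $c\prod_{i\in S}x_i+b$ with $S\neq\emptyset$, $c\geq1$ and $b\neq0$. A finite set $\cF$ of additive and multiplicative polynomials is \emph{admissible} if:
\begin{enumerate}
\item[(i)] the forms $\psi$ of its additive members are pairwise non-proportional, and are simultaneously positive at some point of $(0,\infty)^k$;
\item[(ii)] the sets $S$ of its multiplicative members are distinct, and any two share at most one element;
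\item[(iii)] no prime divides $\prod_{F\in\cF}F(\bx)$ for every $\bx\in\Z^k$.
\end{enumerate}
\end{definition}

\begin{theorem}[Main result]\label{thm:main}
If $\cF$ is admissible, then there are arbitrarily large distinct integers $x_1,\ldots,x_k$ such that $F(\bx)$ is prime for every $F\in\cF$.
\end{theorem}

When all constant terms are $\pm1$, condition (iii) is verified by taking $\bx=0$. This gives the following corollary. Its case $k=2$ contains Theorem~\ref{thm:four} and \cite[Theorem~1.3]{RT}.

\begin{corollary}
Let $\Psi$ be a finite set of pairwise non-proportional linear forms in $k$ variables with non-negative integer coefficients, each involving at least two variables. There are arbitrarily large distinct integers $x_1,\ldots,x_k$ such that
\[
\{x_1,\ldots,x_k\}\cup\{x_ix_j: i<j\}\cup\{\psi(\bx):\psi\in\Psi\}\subset\PP-1.
\]
In particular, all non-empty subset sums and all pairwise products can be placed in $\PP-1$. The same holds for $\PP+1$.
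\end{corollary}

For $k\geq3$ we do not obtain all subset products. Condition (ii) excludes a product $xyz$ occurring together with $xy$, and our bilinear estimate does not control the full pattern of products.

\subsection{Main asymptotic result}

Fix an admissible system $\cF$, and disjoint compact intervals $I_1^0,\ldots,I_k^0\subset(0,\infty)$ of positive length on whose product all the forms $\psi$ are positive. Let $C_0$ be sufficiently large in terms of $k$, and let $0<\delta\leq1/100$ be sufficiently small in terms of $\cF$. For a large real number $N$ put
\[
L=\log N,\qquad I_i=N\cdot I_i^0,\qquad w=\exp(L^{1/10}),\qquad W=\prod_{p\leq w}p.
\]
We count solutions with a weight that favours integers having many divisors.

\begin{definition}[The weight $\rho$]
Let $J=\lfloor\delta\log L/\log C_0\rfloor$. For $j\in[J]=\{1,\ldots,J\}$ set
\[
Y_j=\exp(C_0^jL^\delta),\qquad \mathcal P_j=\PP\cap(Y_j,Y_j^2],\qquad \lambda_j=\sum_{p\in\mathcal P_j}\frac1p\in[\tfrac12,1].
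\]
A \emph{random prime of band $j$} takes the value $p\in\mathcal P_j$ with probability $1/(\lambda_jp)$. Given a fixed integer $\kappa\geq2$, let $u$ be a product of $\kappa J$ independent random primes, $\kappa$ from each band. Define $\rho(x)=\E_u\,u1_{u\mid x}$ and
\begin{equation}\label{eq:Erho}
\E^\rho_{x_i}f(x_i)=\frac1{|I_i|}\sum_{x\in I_i}\rho(x)f(x)=\E_u\frac{u}{|I_i|}\sum_{m:\ um\in I_i}f(um).
\end{equation}
We write $\E^\rho$ for the corresponding average in all the variables.
\end{definition}

\begin{definition}[Regular scales]
A \emph{Siegel zero of level $w$} is a zero in $[1-1/(1000\log w),1)$ of a Dirichlet $L$-function of conductor at most $w$. We call $N$ \emph{regular} if there is no such zero.
\end{definition}

Let $\Lambda_p(n)=\frac p{p-1}1_{p\nmid n}$, and let $\mathfrak S=\prod_p\E_{\bx\in\mathbb F_p^k}\prod_{F\in\cF}\Lambda_p(F(\bx))$ be the Bateman--Horn constant of $\cF$.

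\begin{theorem}[Main asymptotic result]\label{thm:asymp}
We have $0<\mathfrak S<\infty$. If $A\geq1$ and $\kappa$ is sufficiently large in terms of $A$ and the data fixed above, then for all large regular $N$
\[
\E^\rho\prod_{F\in\cF}\Lambda(F(\bx))=\mathfrak S+O(L^{-A}).
\]
\end{theorem}

If $x$ has $\omega_j$ prime divisors in band $j$, then
\begin{equation}\label{eq:rho}
\rho(x)\leq\prod_{j\leq J}(2\omega_j+1)^\kappa\leq L^{O_\kappa(1)}\tau(x).
\end{equation}
Only $N^{k-1/2+o(1)}$ points of $I_1\times\cdots\times I_k$ make some $F(\bx)$ a proper prime power. Theorem~\ref{thm:asymp}, \eqref{eq:rho} and the Cauchy--Schwarz inequality therefore show that, for large regular $N$, this box contains at least
\begin{equation}\label{eq:count}
N^k/(\log N)^{C},\qquad C=C(\cF),
\end{equation}
points at which all the $F(\bx)$ are prime. This is best possible apart from the value of $C$.

\subsection{On the choice of $N$}

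To deduce Theorem~\ref{thm:main} we need arbitrarily large regular $N$. By the Landau--Page theorem, a large level has at most one Siegel zero (see \cite[Section~4]{MTW}). Suppose that $\beta$ is one of level $w$, and define $w'\geq w$ by $1-\beta=1/(1000\log w')$. If $w'<w''<\lfloor w'\rfloor+1$, then a Siegel zero of level $w''$ would be a second Siegel zero of level $w'$. So there is none, and Theorem~\ref{thm:main} follows from Theorem~\ref{thm:asymp}.

The preprint \cite{OAqrh} shows that Dirichlet $L$-functions have no zeros with $\Re s>7/8$. By that result every large $N$ is regular, so Theorem~\ref{thm:asymp} and \eqref{eq:count} hold for all large $N$. We make no other use of it.

\subsection{Earlier work}

The linear case of Theorem~\ref{thm:main} is due to Green, Tao and Ziegler \cite{GT,GTZ}. The pattern in Theorem~\ref{thm:four} comes from Hindman's conjecture on finite colourings of the positive integers. A proof of that conjecture is given in \cite{OAhind}, but it says nothing about a prescribed set of density zero.

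The parity barrier for shifted primes was crossed in the preprints \cite{OApar,OApd} of OpenAI. The determinant method of \cite{OApd} was developed by L\"u, Wang and Wu \cite{LWW}, Lichtman \cite{Li} and Hughes \cite{Hu} to estimate multiplicative functions at shifted primes. The closest result to our bilinear estimate, Theorem~\ref{thm:bil}, is \cite[Theorem~12]{Hu}. It uses the same kind of bands, but has multiplicative coefficients and a fixed number of prime factors. We need arbitrary coefficients and about $J$ prime factors, so we give a full proof.

Several ideas in that proof come from \cite{OApd}: the graph on primitive vectors, the padding by extra primes, the Diophantine condition on vertices, the passage to independent random lines, and the use of the Matom\"aki--Radziwi\l\l\ method \cite{MR} on the major arcs. In place of the combinatorial analysis of closed walks in \cite{OApd} we use a random submatrix inequality in the spirit of \cite{RV}. The idea of applying Cauchy--Schwarz across many factorisations of one product is taken from \cite{RT}.

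\section{Outline of the proof}

From now on $N$ is large and regular. We write $n\sim M$ for $M<n\leq2M$, and $e(\theta)=e^{2\pi i\theta}$. A quantity is \emph{negligible} if it is $O_A(L^{-A})$ for every $A$. The letter $Q$, with or without a subscript, denotes $L^B$ for a fixed $B\geq1$. Implied constants may depend on all fixed parameters, but exponents written $O(1)$ or $\eps$ are independent of $\kappa$, $A$ and $B$. Put
\[
Y=\exp(L^{3\delta}),\qquad \eta=2^J\kappa^{-J/2}.
\]
A product of boundedly many primes from each band has size $Y^{o(1)}$. By taking $\kappa$ large we can make $\eta$ smaller than any given negative power of $L$.

With $c_q$ the Ramanujan sum, we use Heath-Brown's model \cite{HB} and a truncation of it:
\[
\Ls_Q(n)=\sum_{q\leq Q}\frac{\mu(q)}{\varphi(q)}c_q(n)=\sum_{q\leq Q}\mu^2(q)\prod_{p\mid q}(\Lambda_p(n)-1),\qquad \Lf_Q=\Ls_Q1_{|\Ls_Q|\leq L}.
\]

\subsection{Step 1: The additive polynomials}

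Under the weight $\rho$, a product $x_1x_2$ has so many factorisations that it can be eliminated by Cauchy--Schwarz. What remains is controlled by a Gowers norm.

\begin{proposition}[Additive estimate]\label{prop:add}
Let $F_0\in\cF$ be additive, let $g_{F_0}=\Lambda-\Lf_Q$, and let the other $g_F$ be real functions of size $O(L)$. Then for some $\eps>0$
\[
\E^\rho\prod_{F\in\cF}g_F(F(\bx))\ll L^{O(1)}(\eta^{1/2}+Q^{-\eps}).
\]
\end{proposition}

\subsection{Step 2: A bilinear estimate}

Call $\sigma\subset[J]$ \emph{large} if $|\sigma|\geq J/2$. Let $\cA_\sigma$ be the set of products of one prime from each band $j\in\sigma$.

\begin{theorem}[Bilinear estimate]\label{thm:bil}
Fix an integer $b\neq0$. Let $\sigma$ be large, let $N^{1/2}\leq H\leq N^{k+1}$, and let $\gamma_a$ be complex numbers with $|\gamma_a|\leq1$, supported on $\cA_\sigma\cap(V,2V]$ for some $V$. Then
\[
\frac1{HV^2}\sum_{h\sim H}\Big|\sum_a\gamma_a(\Lambda-\Ls_Q)(ah+b)\Big|^2\ll L^{O(1)}Q^{-1/2}.
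\]
\end{theorem}

\subsection{Step 3: The multiplicative polynomials}

A second use of the many factorisations converts Theorem~\ref{thm:bil} into an estimate in which all the variables are long.

\begin{proposition}[Multiplicative estimate]\label{prop:mult}
Let $F=c\prod_{i\in S}x_i+b$ be multiplicative and let $g=\Lambda-\Lf_Q$.
\begin{enumerate}
\item[(i)] If $|S|\geq2$, then for any $f_i\colon\Z\to[-1,1]$
\[
\E^\rho g(F(\bx))\prod_{i\in S}f_i(x_i)\ll L^{O(1)}\eta^{1/4}+L^{O_\kappa(1)}Q^{-1/16}.
\]
\item[(ii)] If $S=\{i\}$ and $f\colon\Z\to[-1,1]$ has period $q$, then $\E^\rho g(F(\bx))f(x_i)\ll qL^{O_\kappa(1)}Q^{-1/4}$.
\end{enumerate}
\end{proposition}

\subsection{Step 4: The main term}

\begin{proposition}[Main-term estimate]\label{prop:term}
We have $0<\mathfrak S<\infty$. If $Q_F\geq Q$ for all $F\in\cF$, then
\[
\E^\rho\prod_{F\in\cF}\Ls_{Q_F}(F(\bx))=\mathfrak S+O(Q^{-1/2}).
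\]
\end{proposition}

These four results are proved in Sections~\ref{sec:add}--\ref{sec:term}.

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
Let $Q_i=L^{B_i}$. We choose $B_1,\kappa,B_2,B_3$ in this order, each large in terms of $A$ and its predecessors. By Lemma~\ref{lem:model} below, passing between $\Lf$ and $\Ls$ in any of our averages has negligible cost.

First replace $\Lambda$ by $\Lf_{Q_1}$ at the additive polynomials, one at a time, and then pass to $\Ls_{Q_1}$. By Proposition~\ref{prop:add} the error is $\ll L^{O(1)}(\eta^{1/2}+Q_1^{-\eps})$. The product of these models is a linear combination, with bounded coefficients, of $Q_1^{O(1)}$ indicator functions of products of residue classes.

Next replace $\Lambda$ by $\Lf_{Q_2}$ at each multiplicative polynomial with $|S|\geq2$. Once the variables outside $S$ are fixed, every other multiplicative polynomial depends on at most one variable, by Definition~\ref{def:adm}(ii). So Proposition~\ref{prop:mult}(i) applies, and the error is
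\[
\ll Q_1^{O(1)}\big(L^{O(1)}\eta^{1/4}+L^{O_\kappa(1)}Q_2^{-1/16}\big).
\]
Now pass to $\Ls_{Q_2}$ and expand all the models into periodic functions. Proposition~\ref{prop:mult}(ii) lets us replace the remaining factors, which involve distinct single variables, by $\Lf_{Q_3}$ and hence by $\Ls_{Q_3}$. This costs $\ll(Q_1Q_2)^{O(1)}L^{O_\kappa(1)}Q_3^{-1/4}$. All three errors are $O(L^{-A})$, and Proposition~\ref{prop:term} completes the proof.
\end{proof}

\section{Preparatory results}

\subsection{Properties of the model}

\begin{lemma}\label{lem:model}
We have $\Ls_Q=\xi_Q*1$, where $\xi_Q\ll(\log Q)^2$ is supported on squarefree integers up to $Q$. Suppose that $n$ is a random integer which is divisible by $l$ with probability $O(1/l)$ for every squarefree $l\leq Y_1$. Then every fixed moment of $|(\Ls_Q-\Lf_Q)(n)|$ is negligible.
\end{lemma}

\begin{proof}
The identity $c_q(n)=\sum_{l\mid(q,n)}l\mu(q/l)$ gives
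\[
\xi_Q(l)=\frac{l\mu(l)}{\varphi(l)}\sum_{m\leq Q/l,\ (m,l)=1}\frac{\mu^2(m)}{\varphi(m)},
\]
which proves the first claim. Hence $\E|\Ls_Q(n)|^j\ll(\log Q)^{2j}\prod_{p\leq Q}(1+2^j/p)\ll(\log L)^{O_j(1)}$. The second claim follows because $|\Ls_Q-\Lf_Q|\leq L^{-j}|\Ls_Q|^{j+1}$ for every $j$.
\end{proof}

By \eqref{eq:Erho}, under $\E^\rho$ the vector $\bx$ is equidistributed modulo every $l\leq Y_1$, with relative error $O(N^{-1/2})$. So the lemma applies to $n=F(\bx)$ for $F\in\cF$.

We also record a local estimate. Let $n_1,\ldots,n_j$, with $j\geq1$, be random residues modulo $p$. Suppose that each vanishes with probability $1/p+O(p^{-2})$, and that any two vanish together with probability $O(p^{-2})$. Expanding $\Lambda_p(n)-1=(1-p1_{p\mid n})/(p-1)$ gives
\begin{equation}\label{eq:local}
\E\prod_{i\leq j}(\Lambda_p(n_i)-1)\ll p^{-2}.
\end{equation}

\subsection{Exchanging primes between two variables}

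Given $\sigma\subset[J]$, let each of $a,a'$ be a product of one random prime from every band $j\in\sigma$. Let each of $u_0,v_0$ be a product of $\kappa-1_\sigma(j)$ random primes from every band $j\in[J]$. All these primes are independent. Write $\bx'=(x_3,\ldots,x_k)$ and $\chi_i(x)=x1_{I_i}(x)/|I_i|$.

\begin{lemma}[Exchange inequality]\label{lem:exch}
Let $G,f$ take values in $[-1,1]$, and put $\tilde f(\bx)=\chi_1(x_1)\chi_2(x_2)f(\bx)$. Then for some large $\sigma$ the quantity $|\E^\rho G(x_1x_2,\bx')f(\bx)|^2$ is
\[
\ll L^4\eta+L^2\Big|\E^\rho_{\bx'}\E_{u_0,v_0,a,a'}\sum_{m_1,m_2\leq N}\frac{\tilde f(u_0am_1,v_0a'm_2,\bx')\tilde f(u_0a'm_1,v_0am_2,\bx')}{m_1m_2}\Big|.
\]
\end{lemma}

\begin{proof}
Let $u,v$ be the random products used for $x_1,x_2$ in \eqref{eq:Erho}. For $\iota\in[\kappa]^J$, form $(u_\iota,v_\iota)$ by exchanging, in each band $j$, the first prime of $u$ with the $\iota_j$-th prime of $v$. This preserves both the law of the pair and its product. So the average in question equals
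\[
\E^\rho_{\bx'}\E_{u,v}\sum_{m_1,m_2\leq N}\frac{G(uvm_1m_2,\bx')}{m_1m_2}\,\E_\iota\tilde f(u_\iota m_1,v_\iota m_2,\bx').
\]
Cauchy--Schwarz removes $G$ at the cost of a factor $L^2$ and produces two independent indices $\iota,\iota'$. If they differ exactly on $\sigma$, then $(u_\iota,v_\iota,u_{\iota'},v_{\iota'})$ has the law of $(u_0a,v_0a',u_0a',v_0a)$. The set $\sigma$ fails to be large with probability at most $\eta$.
\end{proof}

\subsection{Two consequences of regularity}

Let $\Lambda_W=\prod_{p\leq w}\Lambda_p$. The next lemma is Leng's theorem \cite{Le}, in the form \cite[Proposition~4.6]{MTW}. The Siegel correction there is absent because $N$ is regular.

\begin{lemma}\label{lem:gowers}
For each $s\geq2$ there is $\eps_s>0$ such that $\|\Lambda-\Lambda_W\|_{U^s[CN]}\ll\exp(-L^{\eps_s})$ for every fixed $C\geq1$.
\end{lemma}

\begin{lemma}\label{lem:mobius}
Uniformly for $q\leq w$, $l_0\in\Z$, $N^{1/100}\leq x\leq N^{O(1)}$ and $|v|\leq N^{O(1)}$,
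\[
\sum_{l\leq x,\ l\equiv l_0\ (\mathrm{mod}\ q)}\mu(l)l^{iv}\ll x\exp(-L^{1/5}).
\]
\end{lemma}

\begin{proof}
Extracting the factor $(l_0,q)$ and losing $q^{O(1)}$, we reduce to sums of $\mu(l)\chi(l)l^{iv}$ with $\chi$ a character modulo $q$. By regularity and the Vinogradov--Korobov theorem \cite[Section~9.5]{Mo}, the $L$-function of $\chi$ has no zeros with $\Re s\geq1-L^{-7/10}$ and $|\Im s|\leq N^{O(1)}$. As usual, its reciprocal is then $\ll L^{O(1)}$ for $\Re s\geq1-L^{-3/4}$ at these heights. Perron's formula gives a saving of $\exp(-\eps L^{1/4})$.
\end{proof}

\subsection{Random submatrices}

Let $\cV$ be a finite set partitioned into blocks $\cV_{p,\ell}$. Here $p$ runs over a set of primes in $(P,2P]$, and $\ell$ over the $p+1$ lines through the origin in $\mathbb F_p^2$. Let $\Pi_{p,\ell}$ be the coordinate projection onto a block. For a choice $\bl=(\ell_p)_p$ of lines put $\Pi_{\bl}=\sum_p\Pi_{p,\ell_p}$. For a matrix, $\|\cdot\|$ denotes the operator norm.

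\begin{lemma}\label{lem:matrix}
Let $T$ be a Hermitian matrix on $\cV$ whose entries vanish whenever the row and column have the same $p$. Let $r\geq8$ be even, with $2^r\geq2P$. If the $\ell_p$ are independent and uniform, then $\E\tr(\Pi_{\bl}T\Pi_{\bl})^r\leq|\cV|(16r\Theta)^r$, where
\[
\Theta=P^{-1}\|T\|+P^{-1/2}\max\|\Pi_{p,\ell}T\|+\max\|\Pi_{p,\ell}T\Pi_{p',\ell'}\|.
\]
\end{lemma}

\begin{proof}
The matrix Rosenthal inequality \cite[Corollary~7.4]{MJCFT} gives, for independent positive semidefinite matrices $X_i$,
\[
\Big(\E\tr\Big(\sum_i X_i\Big)^{r/2}\Big)^{1/r}\leq\Big(\tr\Big(\sum_i\E X_i\Big)^{r/2}\Big)^{1/r}+\sqrt r\Big(\sum_i\E\tr X_i^{r/2}\Big)^{1/r}.
\]
For a random matrix $M$ put $\|M\|_{(r)}=(|\cV|^{-1}\E\tr(MM^*)^{r/2})^{1/r}$. This is a norm, and it is at most $\sup\|M\|$. Write $\Pi_p=\Pi_{p,\ell_p}$ and $\Pi_S=\sum_{p\in S}\Pi_p$. If $M$ is independent of $\Pi_S$, apply the inequality conditionally on $M$ with $X_p=M\Pi_pM^*$. Since $\sum_p\E\Pi_p$ is at most $P^{-1}$ times the identity, we get
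\begin{equation}\label{eq:ros}
\|M\Pi_S\|_{(r)}\leq P^{-1/2}\|M\|_{(r)}+2\sqrt r\max_{p\in S}\|M\Pi_p\|_{(r)}.
\end{equation}
Apply \eqref{eq:ros} to $\Pi_{S^c}T\Pi_S$, and then, with $S^c$ in place of $S$, to the adjoints of the resulting terms. This gives $\|\Pi_{S^c}T\Pi_S\|_{(r)}\leq4r\Theta$. Finally, the hypothesis on $T$ gives $\Pi_{\bl}T\Pi_{\bl}=4\E_S\Pi_{S^c}T\Pi_S$, where $S$ is a uniformly random subset of the primes.
\end{proof}

\subsection{Equidistribution in $\SL_2(\Z)$}

\begin{lemma}\label{lem:sl2}
There is an absolute $\eps_0>0$ with the following property. Let $N^{1/100}\leq M,M'\leq N^{O(1)}$, let $q\leq\exp(L^{1/2})$, and let $g_0\in\SL_2(\Z/q\Z)$. For any box $\mathcal B\subset(1,2]^2\times[0,1)$, the number of
\[
g=\begin{pmatrix}x&x^*\\y&y^*\end{pmatrix}\in\SL_2(\Z)\quad\text{with}\quad g\equiv g_0\pmod q,\qquad\Big(\frac xM,\frac y{M'},\frac{y^*}y\Big)\in\mathcal B
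\]
equals $C_qMM'\operatorname{vol}(\mathcal B)+O(MM'N^{-\eps_0})$, where $C_q=q^{-3}\prod_{p\nmid q}(1-p^{-2})$.
\end{lemma}

\begin{proof}
By M\"obius inversion, the number of primitive columns $(x,y)$ in the required rectangle and residue class is $qC_q$ times the area, up to $O((M+M')L)$. Each has a completion $g\equiv g_0$, unique up to adding multiples of $q(x,y)$ to the second column. Thus $y^*/(qy)$ is well defined modulo $1$. By the Erd\H os--Tur\'an inequality it suffices to prove, for $h\geq1$, that
\[
\sum_{x,y}e\big(hy^*/(qy)\big)\ll hMM'\min(M,M')^{-1/30}.
\]
As $y^*/y-x^*/x=1/(xy)$, we may assume by symmetry that $M'\leq M$.

Write $y=y_1y_2$ with $y_1\mid q^\infty$ and $(y_2,q)=1$. Rankin's trick shows that at most $(M')^{19/20}N^{o(1)}$ values of $y$ have $y_1>(M')^{1/10}$. Fix any other $y$. The classes of $xy^*$ modulo $qy$ and of $y^*$ modulo $q$ are prescribed. Since $(x,y_1)=1$, the class of $x$ modulo $qy_1$ determines that of $y^*$, while $y^*\equiv\bar x\pmod{y_2}$. The sum over $x$ therefore splits into at most $y_1$ incomplete Kloosterman sums with phase $h\,\overline{qy_1x}/y_2$. By completion and Weil's bound each is $\ll(1+M/y)(hy_2)^{1/2}N^{o(1)}$. Their total is $\ll hM(M')^{-2/5}N^{o(1)}$, which suffices.
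\end{proof}

\section{Proof of the additive estimate}\label{sec:add}

We prove Proposition~\ref{prop:add}. Write $g=\Lambda-\Lf_Q$, and let $\psi=\sum_i\psi_ix_i$ be the linear part of $F_0$. We may assume that $\psi_1\psi_2\neq0$, and we set every $g_F$ equal to zero outside $[1,N^{k+1}]$.

\subsection{Reduction to a Gowers norm}

Apply Lemma~\ref{lem:exch} after normalising by powers of $L$. We take $G$ to be the factor from the multiplicative polynomial involving both $x_1$ and $x_2$, or $G=1$ if there is none. Put $u_1=u_0a$ and $u_2=v_0a'$, and let $u_3,\ldots,u_k$ be the random products for the other variables. The sampled primes are all distinct outside an event of negligible probability, which we discard. For fixed values of these primes we must bound
\begin{equation}\label{eq:addavg}
\E_{\bx}\,g(F_0(\bx))f_1(\bx)\cdots f_s(\bx),
\end{equation}
where $\bx$ is uniform on $\prod_i(I_i\cap u_i\Z)$, $s\geq2$ depends only on $\cF$, and $f_i\ll L$. Each $f_i$ is of one of three kinds:
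\begin{enumerate}
\item[(a)] it is independent of $x_1$, or independent of $x_2$;
\item[(b)] it is a function of $\psi'(\bx)$, for a form $\psi'\neq\psi$ of the system;
\item[(c)] it is a function of $\psi'(x_1a'/a,\,x_2a/a',\,\bx')$, for a form $\psi'$ of the system with $\psi_1'\psi_2'\neq0$.
\end{enumerate}
In cases (a) and (b), $f_i$ is invariant in the direction of a fixed integer vector on which $\psi$ is non-zero. In case (c) it is invariant in the direction of $(\psi_2'a^2,-\psi_1'a'^2,0,\ldots,0)$, on which $\psi$ takes the value
\[
\Delta_{\psi'}=\psi_1\psi_2'a^2-\psi_2\psi_1'a'^2.
\]
This is non-zero because $a,a'$ are large and coprime. Put $\Delta=c_*u_1\cdots u_k\prod_{\psi'}|\Delta_{\psi'}|$, where $c_*$ is a sufficiently divisible constant. Rescaling gives vectors $\be_i\in\prod_ju_j\Z$ such that $f_i$ is invariant under translation by $\be_i$, $\psi(\be_i)=\Delta$, and $|\be_i|,\Delta\leq Y$.

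Let $H=\lfloor N/Y^3\rfloor$. For a large constant $C$ define a seminorm on real functions by
\[
\|f\|_\Delta^{2^s}=\E_{y\leq CN}\,\E_{h^0,h^1\in[H]^s}\prod_{\omega\in\{0,1\}^s}f\Big(y+\Delta\sum_{i\leq s}h_i^{\omega_i}\Big).
\]
For each $y$ the inner average is a power of a box norm, so it is non-negative. Shifting $\bx$ by $\sum h_i\be_i$ with $h_i\in[H]$ changes \eqref{eq:addavg} negligibly, and the shifted $f_i$ does not depend on $h_i$. Moreover, $F_0(\bx)$ takes each value with probability $O(1/N)$: given $\bx'$, that value determines $x_1/u_1$ modulo $u_2$, and $x_1$ then determines $x_2$. The Cauchy--Schwarz inequality for box norms \cite[Appendix~B]{GT} now bounds \eqref{eq:addavg} by $O(L^s\|g\|_\Delta)$ plus a negligible error.

It remains to show that $\E\|g\|_\Delta\ll L^{O(1)}Q^{-\eps}$, where the expectation is over the sampled primes. We write
\[
g=(\Lambda-\Lambda_W)+(\Lambda_W-\Ls_Q)+(\Ls_Q-\Lf_Q).
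\]
The last term has negligible seminorm by H\"older's inequality and Lemma~\ref{lem:model}.

\subsection{The term $\Lambda-\Lambda_W$}

Restrict this function to $[2CN]$, and extend the sum over $y$ to $\Z$ by positivity. The law of $\Delta(h_i^1-h_i^0)$ has a non-negative Fourier transform with integral $1/H$. Fourier expansion of these $s$ laws, followed by the Gowers--Cauchy--Schwarz inequality, gives
\[
\|\Lambda-\Lambda_W\|_\Delta^{2^s}\ll(N/H)^s\|\Lambda-\Lambda_W\|_{U^s[2CN]}^{2^s}.
\]
By Lemma~\ref{lem:gowers} this is negligible, provided that $3\delta<\eps_s$.

\subsection{The term $\Lambda_W-\Ls_Q$}

We claim that, with negligible error, $y$ and the $h_i^0,h_i^1$ may be taken uniform modulo $W$. Expand the product and the functions $\Ls_Q$. Up to fixed powers of $L$, each term is a bounded function, of period at most $Q^{2^s}$, times the indicator that some of the $2^s$ linear forms are coprime to $W$. Truncate inclusion--exclusion for this indicator at $j=\lceil L^{1/2}\rceil$ primes. All moduli that occur are $N^{o(1)}$, so the two averages of the truncated sum agree up to $O(N^{-1/2})$. Under either average, Bonferroni's inequalities bound the truncation error by $O((2^s\sum_{p\leq w}1/p)^j/j!)=O(e^{-j})$. This proves the claim.

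Now $\Lambda_W-\Ls_Q=\sum_{q\mid W,\,q>Q}\prod_{p\mid q}(\Lambda_p-1)$. A non-empty product of factors $\Lambda_p-1$ at our linear forms has mean $O(p^{-2})$ if $p\nmid\Delta$, by \eqref{eq:local}, and mean $O(1/p)$ in any case. By the Chinese remainder theorem, $\|\Lambda_W-\Ls_Q\|_\Delta^{2^s}$ is, up to a negligible error,
\[
\ll\sum_{q\mid W,\ q>Q}\frac{\tau(q)^{O(1)}(q,\Delta)}{q^2}\ll L^{O(1)}Q^{-1/4}+\sum_{q\mid W,\ q>Q^{1/2}}\frac{\tau(q)^{O(1)}}q1_{q\mid\Delta}.
\]
So it suffices to show that each squarefree $q>Q^{1/2}$ divides $\Delta$ with probability $O(LQ^{-\eps})$.

Passing to a divisor, we may assume that $q>Q^{1/2}$ is either prime or at most $Q$. Thus $\tau(q)\leq Q^{o(1)}$, and $(q,u_1\cdots u_k)=1$ with all but negligible probability. In that case $q\mid\Delta$ implies that some $\Delta_{\psi'}$ is divisible by a divisor $q'\gg Q^{1/(2s)}$ of $q$ coprime to $c_*aa'$. Given all the other primes, this confines one chosen prime factor of $a$ to at most $\tau(q')$ classes modulo $q'$. Each class has probability $O(1/Y_1+L/q')$. Summing over $q'$ completes the proof. \qed

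\section{Proof of the bilinear estimate}\label{sec:bil}

In this section we prove Theorem~\ref{thm:bil}; the letters $a,a',u,v$ now denote ordinary variables. We may assume that $Y_1/2\leq V\leq Y^{o(1)}$. We freely use divisor moment bounds, including Shiu's bound \cite{Sh} in the form $\sum_{h\ll H}\tau(ah+b)^j\ll HL^{O_j(1)}$.

\subsection{Type I terms}

Let $U=N^{1/100}$. For $n>U$, Vaughan's identity gives
\begin{equation}\label{eq:vaughan}
(\Lambda-\Ls_Q)(n)=(\log n)(\xi_1*1)(n)-(\xi_2*1)(n)+(\mu_{>U}*1*\Lambda_{>U})(n),
\end{equation}
where $\xi_1=\mu_{\leq U}$ and $\xi_2=\mu_{\leq U}\cdot\log+\xi_Q+\mu_{\leq U}*\Lambda_{\leq U}$. Let $\xi$ be either sequence, and put $\hat\xi(q)=\sum_{q\mid l}\xi(l)/l$. Then $\xi\ll L$ and $\hat\xi(q)\ll L^2/q$.

For $q\leq Q$ the quantity $\hat\xi(q)$ is negligible. Indeed, by the prime number theorem the corresponding sums for $\mu_{\leq U}$ and $\mu_{\leq U}\cdot\log$ are $0$ and $-\mu(q)/\varphi(q)$, up to negligible errors. That for $\xi_Q$ is $\mu(q)/\varphi(q)$, and that for $\mu_{\leq U}*\Lambda_{\leq U}$ is $\sum_{n\leq U}\hat\xi_1(q/(q,n))\Lambda(n)/n$.

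If $(ll',aa')=1$, then the conditions $l\mid ah+b$ and $l'\mid a'h+b$ hold for a set of $h$ of density $(ll')^{-1}\sum_{q\mid(l,l')}c_q(b(a-a'))$. All prime factors of $aa'$ exceed $Y_1$, so the other pairs $l,l'$ make a negligible difference. Hence
\[
\frac1H\sum_{h\sim H}(\xi*1)(ah+b)\,(\xi*1)(a'h+b)=\sum_q\hat\xi(q)^2c_q(b(a-a'))+O(L^{O(1)}/Y_1).
\]
Since $|c_q(n)|\leq(q,n)$, the sum of $|c_q(b(a-a'))|$ over distinct $a,a'\sim V$ is $O(V^2\tau(q))$. The terms $a=a'$ are negligible, and $\sum_q\tau(q)\hat\xi(q)^2\ll L^4Q^{-1/2}$. This gives the required bound for $\xi*1$. The factor $\log(ah+b)=\log a+\log h+O(1/H)$ costs only a power of $L$.

\subsection{The determinant equation}

Consider the last term of \eqref{eq:vaughan}. Multiples of proper prime powers exceeding $U$ have density $O(U^{-1/3})$, and $V=N^{o(1)}$. So we may restrict $\Lambda_{>U}$ to primes.

Let $j^*=\max\sigma$, $\sigma'=\sigma\setminus\{j^*\}$ and $K=|\sigma'|\geq J/3$. Write $a=pd$ with $p\in\mathcal P_{j^*}$ and $d\in\cA_{\sigma'}$. At the cost of $L^{O(1)}$, restrict to $p\sim P$ and $d\sim D$, where $P\geq Y_{j^*}$ and $PD\asymp V$. Put
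\[
Z=P^{3/C_0}.
\]
The separation of the bands gives $d\leq Z$. Also $Z^4\leq w$, and $Z$ exceeds every fixed power of $L$. Exponents in $Z^{O(1)}$ will be absolute, so such factors are as small a power of $P$ as we wish.

After a further dyadic decomposition we are left with functions $\alpha*\beta$, where
\[
\alpha_m=(\mu_{>U}*1)(m)1_{m\sim M_1}1_{\tau(m)\leq Z},\qquad\beta_n=(\log n)1_{\PP}(n)1_{n\sim M_2},
\]
$M_1,M_2\geq U$ and $X=M_1M_2\asymp HV$. The inserted condition $\tau(m)\leq Z$ changes $(\alpha*\beta)(n)$ by $O(L\tau(n)^3/Z)$, which is harmless.

Extend the outer sum to all $h\geq1$ and expand the square. The $O(V^2/Y_1)$ pairs with $(a,a')>1$ contribute negligibly. For coprime $a=pd$ and $a'=p'd'$, the equations $m'n=ah+b$ and $mn'=a'h+b$ have a solution $h$ exactly when
\[
t=amn'-a'm'n-b(a-a')
\]
vanishes. For a function $\mathcal G$ on $\Z$ define
\[
\Sigma(\mathcal G)=\sum_{(a,a')=1}\ \sum_{m,n,m',n'}\gamma_a\alpha_m\beta_n\,\overline{\gamma_{a'}}\alpha_{m'}\beta_{n'}\,\mathcal G(t).
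\]
It remains to prove that $\Sigma(1_{\{0\}})/(XV)$ is negligible.

Fix a smooth even $\phi\geq0$ supported on $[-1,1]$ with integral $1$. Put $V_0=V/Z^8$ and
\[
\cK(t)=\frac{\phi(t/V_0)}{V_0}\sum_{q\leq Z^4}c_q(t),\qquad\cE=1_{\{0\}}-\cK.
\]
Then $\cK\ll Z^{O(1)}/P$, and both functions are supported on $|t|\leq V$. By Poisson summation, the Fourier transform of $\cE$ is $\widehat\cE(\theta)=1-\sum_{\zeta}\hat\phi(V_0(\theta-\zeta))$, where $\zeta$ runs over the rationals of denominator at most $Z^4$. These are $Z^{-8}$-separated. So $\widehat\cE\ll1$ everywhere, and
\begin{equation}\label{eq:Ehat}
\widehat\cE(\theta)\ll Z^{-4}\quad\text{if }|\theta-\zeta|\leq Z^4/V\text{ for some such }\zeta.
\end{equation}

\subsection{The major arcs}

\begin{lemma}\label{lem:major}
We have $\Sigma(\cK)\ll XV/Z$.
\end{lemma}

\begin{proof}
The condition $(a,a')=1$ says that $(d,d')=1$ and $p\neq p'$. Terms with $p=p'$ have $|dmn'-d'm'n|\ll Z$, so they number $O(PXZ^{O(1)})$ and can be added at a cost of $O(XZ^{O(1)})$. Now fix $d$, $d'$, $q$, and the classes modulo $q$ of $p,m,n,p',m',n'$. There are $Z^{O(1)}$ choices, and $c_q(t)$ is constant for each.

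In terms of
\[
y_0=X\log\frac{amn'}{a'm'n},\quad y_1=\log\frac{a'm'n}{VX},\quad y_2=\log\frac aV,\quad y_3=\log\frac{a'}V
\]
we have $t/V=e^{y_1}X(e^{y_0/X}-1)-b(e^{y_2}-e^{y_3})$. So $\phi(t/V_0)$ agrees with a smooth function of $(y_0,\ldots,y_3)$, supported in a fixed compact set, whose derivatives of order $j$ are $O_j(Z^{8j})$. Apply Fourier inversion to this function, discard the frequencies exceeding $X^{1/2}$, and use Cauchy--Schwarz on each unit interval of the frequency dual to $y_0$. We obtain
\begin{equation}\label{eq:major}
\Sigma(\cK)\ll XZ^{O(1)}+XPZ^{O(1)}\sup\int_I|\tilde\gamma(v)\tilde\alpha(v)\tilde\beta(v)|^2\,dv.
\end{equation}
Here $I\subset[-X^2,X^2]$ is an interval of length $X$, and
\[
\tilde\gamma(v)=\frac1P\sum_{p\sim P}\gamma'_pp^{iv},\qquad\tilde\alpha(v)=\frac1{M_1}\sum_m\alpha_mm^{iv},\qquad\tilde\beta(v)=\frac1{M_2}\sum_n\beta_nn^{iv},
\]
where $|\gamma_p'|\leq1$ and each of $m,n$ is restricted to a class modulo some $q\leq Z^4$.

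Let $C_1$ be a large absolute constant. By the mean value theorem for $\tilde\alpha\tilde\beta$, the set where $|\tilde\gamma|\leq Z^{-C_1}$ contributes $O(Z^{-2C_1}L^{O(1)})$ to the integral. A $1$-separated set $\mathcal T\subset I$ on which $|\tilde\gamma|>Z^{-C_1}$ satisfies, by \cite[Lemma~8]{MR},
\[
|\mathcal T|\ll X^{4C_1\log Z/\log P}Z^{2C_1}\exp\big(O(L\log L/\log P)\big)\leq X^{12C_1/C_0+o(1)}.
\]
Van der Corput's estimates \cite[Chapter~8]{IK} give $\sum_{n\sim M_2}n^{iv}\ll M_2/(1+|v|)+M_2^{1-\eps}$ for $|v|\leq2X^2$, with $\eps>0$ depending only on $k$. By duality,
\[
\sum_{v\in\mathcal T}|\tilde\beta(v)|^2\ll L^2(L+|\mathcal T|M_2^{-\eps})\ll L^3
\]
once $C_0$ is large. Finally, $\tilde\alpha(v)\ll Z^{-C_1}$ throughout $I$. To see this, remove the condition $\tau(m)\leq Z$ by a high divisor moment, and apply Lemma~\ref{lem:mobius} to the M\"obius variable in $\mu_{>U}*1$. The integral in \eqref{eq:major} is therefore $O(Z^{-2C_1}L^{O(1)})$, and the lemma follows.
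\end{proof}

\subsection{Removing bad pairs}

Call a pair $(x,y)$ of positive integers \emph{good} if $x,y$ are coprime and $\|\nu\bar x/y\|_{\mathbb R/\Z}>P^{-3/4}$ for all integers $1\leq\nu\leq P^{1/4}$, where $\bar xx\equiv1\pmod y$. For coprime $x,y$ this is equivalent to saying that
\begin{equation}\label{eq:good}
|w_2|\leq yP^{-3/4},\qquad|xw_2-yw_1|\leq P^{1/4}
\end{equation}
has no non-zero solution $\bw\in\Z^2$. Let $\Sigma^*$ be the part of $\Sigma(\cE)$ in which both $(pm,n)$ and $(p'm',n')$ are good.

\begin{lemma}\label{lem:bad}
We have $\Sigma(\cE)-\Sigma^*\ll XP^{3/4}Z^{O(1)}$.
\end{lemma}

\begin{proof}
A term has size $O(Z^{O(1)})$ if $t=0$, and $O(Z^{O(1)}/P)$ otherwise. Recall that $n,n'$ are primes exceeding $U$. If one of the two pairs is not coprime, then $n\mid m$ or $n'\mid m'$. This forces $amn'=a'm'n$, as the difference is $O(V)$. There are $O(VXL^{O(1)})$ such terms, and they have $t\neq0$, so they are acceptable.

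Among the other terms, each choice of $(a,a',m,n)$ allows only $O(1)$ pairs $(m',n')$, since the reduced fraction $m'/n'$ lies in an interval of length $O(M_2^{-2})$. By symmetry suppose that $(pm,n)$ is not good. Then
\[
pmw_2-nw_1=\nu,\qquad1\leq\nu\leq P^{1/4},\qquad|w_2|\leq nP^{-3/4},
\]
for some non-zero integers $w_1,w_2$. As $|pmw_2|\ll P^{1/4}X$, divisor moment bounds show that this occurs for $O(P^{1/2}XL^{O(1)})$ triples $(p,m,n)$. This deals with the terms $t\neq0$.

For $t=0$, fix such a triple, its vector $\bw$, and $d,d'$. Put $\nu'=a'm'w_2-dn'w_1$. Then
\[
n\nu'=bw_2(a'-a)+dn'\nu,
\]
so $\nu'\ll ZP^{1/4}$. Since $mn'\equiv b\pmod{p'}$, the prime $p'$ divides $m\nu'+bdw_1$. This integer is non-zero, for otherwise $m\mid bdw_1$ and hence $m\mid bd\nu$, although $0<|bd\nu|<m$. Each $\nu'$ therefore allows $O(L)$ values of $p'$. So there are $O(P^{3/4}XZ^{O(1)})$ such terms.
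\end{proof}

\subsection{The matrix}

Let $R\geq2$ be a fixed integer. Exponents written $O(1)$ are independent of $R$. Let $\mathcal U_R$ be the set of squarefree integers composed of exactly $R$ primes from each band in $\sigma'$. For coprime $d,d'\in\cA_{\sigma'}$ put
\[
\varsigma(d,d')=\sum_{v\in\mathcal U_{R-1},\ (v,dd')=1}\frac1v,\qquad\varsigma=\frac12\prod_{j\in\sigma'}\frac{\lambda_j^{R-1}}{(R-1)!}.
\]
All the primes involved exceed $Y_1$, so
\begin{equation}\label{eq:pad}
\varsigma(d,d')\geq\varsigma,\qquad\sum_{u\in\mathcal U_R}\frac1u\leq2R^{-K}\varsigma.
\end{equation}

Let $\cV$ consist of the triples $(u,p,\bz)$ in which $u\in\mathcal U_R$, $p\sim P$ is prime, and $\bz=(ux,y)$ is a primitive vector with
\[
x\sim pM_1,\qquad y\sim M_2,\qquad(x,y)\text{ good}.
\]
We do not require that $p\mid x$. Note that $|\cV|\leq XY$. The block $\cV_{p,\ell}$ consists of the triples with given $p$ and with $\bz\bmod p\in\ell$. The \emph{slope} of $\bz$ is $z_1/z_2$.

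Given $(u,p,\bz),(u',p',\bz')\in\cV$, write $v=(u,u')$, $d=u/v$ and $d'=u'/v$. If $p\neq p'$ and $d,d'\in\cA_{\sigma'}\cap(D,2D]$, define the corresponding entry of $T$ to be
\begin{equation}\label{eq:T}
\frac{\varsigma\sqrt{dd'}}{2D\varsigma(d,d')}\,\gamma_{pd}\overline{\gamma_{p'd'}}\ \cE\Big(\frac{\det(\bz,\bz')}v-b(pd-p'd')\Big).
\end{equation}
All other entries are zero. The matrix $T$ is Hermitian, and the first factor in \eqref{eq:T} is at most $1$.

\begin{lemma}\label{lem:norm}
We have $\|T\|\ll P$.
\end{lemma}

\begin{proof}
There are at most $Z^2$ pairs $(d,d')$. For each, different values of $v$ occupy disjoint sets of rows and of columns. So it suffices to bound by $O(VL/Z^4)$ the norm of the part with given $(v,d,d')$. We may drop the factors in front of $\cE$. We may also drop the condition $p\neq p'$, since removing the diagonal blocks of a matrix at most doubles its norm.

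Put $\by=(z_1/v,z_2)$ and $\by'=(z_1'/v,z_2')$. An entry vanishes unless the slopes of these vectors differ by $O(V/M_2^2)$. Cutting the line into intervals of this length, we may assume that all slopes are within $O(V/M_2^2)$ of that of one row $\by_0=(dx_0,y_0)$. Then all the vectors lie in a parallelogram
\[
\Omega=\{\bw:|w_2|\leq2M_2,\ |\det(\by_0,\bw)|\leq CV\}
\]
of area $\asymp V$. Since $(x_0,y_0)$ is good, testing \eqref{eq:good} with $(w_1,dw_2)$ shows that $P^{-4/5}\Omega$ contains no non-zero integer vector. By Minkowski's second theorem, $\Z^2$ has a positively oriented basis in which the integer points of $\Omega$ have coordinates $|n_1|\leq N_1$, $|n_2|\leq N_2$, where $N_1N_2\asymp V$ and $1\leq N_2\leq N_1\ll P^{4/5}$.

In these coordinates $\det(\by,\by')=n_1n_2'-n_2n_1'$. So $E_\theta=(e(\theta\det(\by,\by')))_{\by,\by'}$ is a submatrix of the tensor product of $(e(\theta n_1n_2))_{n_1,n_2}$ with its adjoint. Choose a reduced fraction $j/q$ with $q\leq V/Z^4$ and $|\theta-j/q|\leq Z^4/(qV)$. Then
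\[
\|E_\theta\|\ll\sum_{|n|\leq2N_2}\min\big(N_1,\|n\theta\|_{\mathbb R/\Z}^{-1}\big)\ll(V/q+N_1+q)L.
\]
Using \eqref{eq:Ehat} when $q\leq Z^4$, we get $|\widehat\cE(\theta)|\,\|E_\theta\|\ll VL/Z^4$ for every $\theta$.

For test vectors $f(p,\by)$ and $f'(p',\by')$, put $f_\theta(\by)=\sum_pf(p,\by)e(-\theta bdp)$, and define $f'_\theta$ likewise with $d'$. The sesquilinear form of our matrix is
\[
\int_0^1\widehat\cE(\theta)\sum_{\by,\by'}e(\theta\det(\by,\by'))f_\theta(\by)\overline{f'_\theta(\by')}\,d\theta.
\]
By Cauchy--Schwarz and Parseval's identity this is $O(VLZ^{-4}\|f\|_2\|f'\|_2)$.
\end{proof}

\begin{lemma}\label{lem:blocks}
We have $\|\Pi_{p,\ell}T\|\ll(R^KP)^{1/2}$ and $\|\Pi_{p,\ell}T\Pi_{p',\ell'}\|\ll1$.
\end{lemma}

\begin{proof}
Write $T=T_0-T_1$ according to $\cE=1_{\{0\}}-\cK$. Both matrices are Hermitian. Fix a row $(u,p,\bz)$ with $\bz=(ux,y)$. We show that in this row:
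\begin{enumerate}
\item[(a)] $T_0$ has $O(R^KP)$ non-zero entries;
\item[(b)] $T_0$ has at most one non-zero entry in each block;
\item[(c)] $T_1$ has $O(Z^3)$ non-zero entries in each block.
\end{enumerate}
There are $O(P^2)$ blocks, and the entries of $T_1$ are $O(Z^{O(1)}/P)$. The lemma then follows from Schur's test.

(a) There are at most $R^K$ choices of $d\mid u$ and $O(D)$ choices of $d'$. Fix them, and write $\bz'=(u'x',y')$. A non-zero entry requires
\[
d(xy'-bp)=d'(x'y-bp').
\]
Thus $(x',y')$ determines $p'$, and $y'$ is determined modulo $d'$ because $(bpd,d')=1$. The difference of two solutions $(x',y')$ therefore has the form $(w_1,d'w_2)$ with
\[
|w_2|\leq M_2/d',\qquad|dxw_2-yw_1|\leq|b|P.
\]
This parallelogram has area $O(P/D)$. If it contains two independent integer vectors, it contains $O(P/D)$ integer points. Otherwise its integer points are the multiples $j\bw$ of one vector, and testing \eqref{eq:good} with $(w_1,dw_2)$ gives $j\ll P^{3/4}\leq P/D$. This proves (a).

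(b) Suppose that $(u_i',p',\bz_i')$, $i=1,2$, give non-zero entries in the same block, with $u_i'=ud_i'/d_i$. Then $\det(\bz,\bz_i')=b(up-u_i'p')$. Modulo $p'$ the two vectors $\bz_i'$ are proportional and have the same non-zero determinant against $\bz$. Hence $\bz_1'-\bz_2'=p'\bw'$ with $\bw'\in\Z^2$. The vector $\bw=d_1d_2(w_1'/u,w_2')$ is integral, since $p'\nmid u$, and it satisfies
\[
xw_2-yw_1=b(d_1d_2'-d_2d_1')\ll Z^2,\qquad|w_2|\leq Z^2M_2/P.
\]
Goodness gives $\bw=0$. So $\bz_1'=\bz_2'$ and $u_1'=u_2'$.

(c) Fix $d,d'$ and the block. The slopes of the relevant $\bz'$ lie in an interval of length $O(vV/M_2^2)$. Any two of these vectors have determinant a non-zero multiple of $vp'$, so their slopes differ by $\gg vP/M_2^2$. Hence there are $O(V/P)=O(Z)$ of them.
\end{proof}

Let $r=2\lceil L^{3\delta}\rceil$, so that $Y^{1/r}\ll1$ and $2^r\geq2P$. Lemmas~\ref{lem:matrix}, \ref{lem:norm} and~\ref{lem:blocks} give, for some constant $C$,
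\begin{equation}\label{eq:random}
\E\tr(\Pi_{\bl}T\Pi_{\bl})^r\leq XY(CrR^{K/2})^r.
\end{equation}
The next lemma transfers this bound to every individual choice of lines.

\begin{lemma}\label{lem:trace}
For any $\bl,\bl'$ we have $\tr(\Pi_{\bl}T\Pi_{\bl})^r-\tr(\Pi_{\bl'}T\Pi_{\bl'})^r\ll X$.
\end{lemma}

\begin{proof}
The first trace is a sum over closed walks $(u_i,p_i,\bz_i)_{i\leq r}$ with $\bz_i\bmod p_i\in\ell_{p_i}$. Given a walk of non-zero weight, let $g\in\SL_2(\Z)$ be the unique matrix with first column $\bz_1$ and with $\theta=y^*/y\in[0,1)$, in the notation of Lemma~\ref{lem:sl2}. Write $\bz_i=g\bw_i$. Consecutive slopes differ by at most $Y^{o(1)}/M_2^2$, so $w_{i,2}=\det(\bz_1,\bz_i)$ has size at most $Y^{o(1)}$. Also
\begin{equation}\label{eq:coords}
z_{i,2}=y(w_{i,1}+\theta w_{i,2}),\qquad z_{i,1}=x(w_{i,1}+\theta w_{i,2})-w_{i,2}/y.
\end{equation}
It follows that $\frac12\leq w_{i,1}+\theta w_{i,2}\leq2$ and $|\bw_i|\leq Y$.

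Call $(u_i,p_i,\bw_i)_{i\leq r}$ the \emph{shape} of the walk. There are $Y^{O(r)}=N^{o(1)}$ shapes. By \eqref{eq:T}, the weight of a walk depends only on its shape, and is at most $2^r$ in modulus. Fix a shape, and put $M=u_1p_1M_1$. The matrices $g$ that give a walk of this shape are described by two kinds of condition.

The congruence conditions are $u_i\mid(g\bw_i)_1$ and $g\bw_i\bmod p_i\in\ell_{p_i}$. They select classes in $\SL_2(\Z/q\Z)$, where $q\leq Y^r$ is the least common multiple of the $u_ip_i$. No $p_i$ divides any $u_j$, and $\SL_2(\mathbb F_p)$ acts transitively on lines. By the Chinese remainder theorem, the number of selected classes is independent of $\bl$.

The other conditions concern size and goodness. The size conditions are read off from \eqref{eq:coords}. For goodness, choose $\bw_i^*\ll Y$ with $\det(\bw_i,\bw_i^*)=1$. The inverse of $z_{i,1}/u_i$ modulo $z_{i,2}$ is $u_i(g\bw_i^*)_2$, so the conditions are
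\[
\Big\|\nu u_i\frac{w_{i,1}^*+\theta w_{i,2}^*}{w_{i,1}+\theta w_{i,2}}\Big\|_{\mathbb R/\Z}>P^{-3/4}\qquad(1\leq\nu\leq P^{1/4}).
\]
Where the denominators lie in $[\frac12,2]$, these restrict $\theta$ to a union of $Y^{O(1)}$ intervals. Altogether $(x/M,y/M_2,\theta)$ must lie in a region of $(1,2]^2\times[0,1)$ that is independent of $\bl$. Its boundary is contained in $Y^{O(1)}$ graphs of functions with Lipschitz constant $Y^{O(1)}$.

Approximate this region from inside and outside by cubes of side $N^{-\eps_0/4}$, and apply Lemma~\ref{lem:sl2}. Every class modulo $q$ contains the same number of suitable $g$, up to an error $MM_2N^{-\eps_0/4+o(1)}$. Since $MM_2\leq XY$, summing over the $N^{o(1)}$ classes and shapes proves the lemma.
\end{proof}

\subsection{Completion of the proof}

For every $p$ take $\ell_p$ to be the line $z_1\equiv0$, and put $T_*=\Pi_{\bl}T\Pi_{\bl}$. Define a real vector $\Phi$ on $\cV$, supported on these blocks, by
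\[
\Phi(u,p,(upm,n))=u^{-1/2}\alpha_m\beta_n.
\]
If $\beta_n\neq0$, then $n$ is a prime exceeding $u$, so $(upm,n)$ is primitive whenever $(pm,n)$ is good. Summing over $v$ in \eqref{eq:T}, and using \eqref{eq:pad}, we find that
\begin{equation}\label{eq:lift}
\langle T_*\Phi,\Phi\rangle=\frac{\varsigma}{2D}\Sigma^*,\qquad\|\Phi\|_2^2\leq S_0:=\varsigma R^{-K}PXL^{O(1)}.
\end{equation}
Here $S_0\geq X$, because $\varsigma R^{-K}\geq L^{-O_R(1)}$.

Partition $\cV$ by slope into consecutive windows of length $Y/M_2^2$. Then $T_*$ connects only equal or adjacent windows. Let $\Phi_i$ be the restriction of $\Phi$ to window $i$, and let $t_i$ be the norm of the compression of $T_*$ to windows $i-1,i,i+1$. The slopes of distinct vectors $\bz$ differ by $\gg M_2^{-2}$, so $\|\Phi_i\|_2^2\leq Y^{O(1)}$. Passing to a block diagonal part does not increase Schatten norms. Hence \eqref{eq:random} and Lemma~\ref{lem:trace} give
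\[
\sum_it_i^r\leq3\tr T_*^r\ll XY(CrR^{K/2})^r.
\]
By H\"older's inequality,
\[
|\langle T_*\Phi,\Phi\rangle|\leq3\sum_it_i\|\Phi_i\|_2^2\leq3\Big(\sum_it_i^r\Big)^{1/r}\Big(\max_i\|\Phi_i\|_2^2\Big)^{1/r}S_0^{1-1/r}\ll rR^{K/2}S_0.
\]
Now \eqref{eq:lift} gives $\Sigma^*\ll XVL^{O(1)}R^{-K/2}$. Since $K\gg\log L$ and $R$ is arbitrary, $\Sigma^*/(XV)$ is negligible. With Lemmas~\ref{lem:major} and~\ref{lem:bad}, this proves Theorem~\ref{thm:bil}. \qed

\section{Proof of the multiplicative estimate}\label{sec:mult}

Let $\sigma$ be large, and let $a$ be the random element of $\cA_\sigma$ used in Lemma~\ref{lem:exch}. For $g=\Lambda-\Lf_Q$ and a bounded function $\gamma$, put
\[
\mathcal M_\gamma(h)=\max_I\big|\E_a1_I(a)\gamma(a)g(ah+b)\big|,
\]
where $I$ runs over intervals. We claim that for fixed $j$, uniformly in $\gamma$,
\begin{equation}\label{eq:max}
\sum_{N^{1/2}<h\leq N^{k+1}}\frac{\tau(h)^j\mathcal M_\gamma(h)}h\ll L^{O_j(1)}Q^{-1/4}.
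\end{equation}
Each value $a$ has probability at most $2^J/a\leq L/a$. Split into dyadic ranges $a\sim V$ and $h\sim H$, and expand $1_I$ into additive characters. Its Fourier transform is $O(\min(V,\|\theta\|_{\mathbb R/\Z}^{-1}))$ for every $I\subset(V,2V]$, so this removes the maximum at a cost of $O(L)$. Lemma~\ref{lem:model} lets us replace $\Lf_Q$ by $\Ls_Q$. Cauchy--Schwarz in $h$ and Theorem~\ref{thm:bil} then give \eqref{eq:max}.

Write $\rho_0(x)=\E_{u_0}u_01_{u_0\mid x}$. This function also satisfies \eqref{eq:rho}.

\begin{proof}[Proof of Proposition~\ref{prop:mult}(i)]
We may assume that $1,2\in S$ and ignore the variables outside $S$. Following a standard device (see for instance \cite{PP}), we replace $f_1$ by the dual function
\[
\mathcal D(x_1)=\E^\rho_{(x_i)_{i\in S\setminus\{1\}}}\,g(F(\bx))\prod_{i\in S\setminus\{1\}}f_i(x_i)\ll L.
\]
If $\mathcal I$ is the average to be bounded, then Cauchy--Schwarz gives
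\[
\mathcal I^2\ll\E^\rho_{x_1}\mathcal D(x_1)^2=\E^\rho g(F(\bx))\mathcal D(x_1)\prod_{i\in S\setminus\{1\}}f_i(x_i).
\]
Apply Lemma~\ref{lem:exch} with $f$ a normalised version of $\mathcal D(x_1)f_2(x_2)$, placing all other factors in $G$. The averages over $a$ and $a'$ separate, and we get
\[
\mathcal I^4\ll L^{O(1)}\eta+L^{O(1)}\E_{u_0,v_0}\sum_{m_1,m_2\leq N}\frac{\big|\E_a(\chi_1\mathcal D)(u_0am_1)\,(\chi_2f_2)(v_0am_2)\big|^2}{m_1m_2}.
\]

Fix $v_0$ and $m_2$, and put $\gamma(a)=(\chi_2f_2)(v_0am_2)$. Insert the definition of $\mathcal D$ and remove $\chi_1$ by partial summation in $a$. The inner average is then
\[
\ll\E^\rho_{(x_i)_{i\in S\setminus\{1\}}}\mathcal M_\gamma(h),\qquad h=cu_0m_1\prod_{i\in S\setminus\{1\}}x_i,
\]
and it is also $O(L)$. All these $h$ lie in the range of \eqref{eq:max}. The pairs $(u_0,m_1)$ with $u_0m_1=x$ have total weight at most $\rho_0(x)/x$. By \eqref{eq:rho}, each $h$ therefore has total weight $\ll L^{O_\kappa(1)}\tau(h)^{2k}/h$. Now \eqref{eq:max} gives
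\[
\mathcal I^4\ll L^{O(1)}\eta+L^{O_\kappa(1)}Q^{-1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mult}(ii)]
Take $\sigma=[J]$. By \eqref{eq:Erho}, the average equals
\[
\sum_x\frac{\rho_0(x)}x\,\E_a\chi_i(ax)f(ax)g(acx+b).
\]
Only $x$ with $N^{1/2}<cx\leq N$ contribute. For $x$ in a fixed class modulo $q$, the factor $f(ax)$ is a fixed function $\gamma(a)$, and the inner average is $O(\mathcal M_\gamma(cx))$. The result follows from \eqref{eq:max} on summing over the classes.
\end{proof}

\section{Proof of the main-term estimate}\label{sec:term}

\begin{proof}[Proof of Proposition~\ref{prop:term}]
For $\mathcal G\subset\cF$ put
\[
\beta_p(\mathcal G)=\E_{\bx\in\mathbb F_p^k}\prod_{F\in\mathcal G}\big(\Lambda_p(F(\bx))-1\big).
\]
For large $p$, each $F\in\cF$ vanishes with probability $1/p+O(p^{-2})$. The reductions of the $F$ are irreducible and pairwise non-proportional, so any two vanish together with probability $O(p^{-2})$. By \eqref{eq:local}, $\beta_p(\mathcal G)\ll p^{-2}$ whenever $\mathcal G\neq\emptyset$. The factor of $\mathfrak S$ at $p$ is $\sum_{\mathcal G}\beta_p(\mathcal G)=1+O(p^{-2})$, and it is positive by Definition~\ref{def:adm}(iii). Hence $0<\mathfrak S<\infty$.

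Expand the models and use the equidistribution of $\bx$ to moduli at most $Y_1$. Up to a negligible error, the average in the proposition equals
\[
\sum_{\substack{(q_F)_{F\in\cF}\\ q_F\leq Q_F\text{ squarefree}}}\ \prod_p\beta_p(\{F:p\mid q_F\}).
\]
Without the upper bounds on the $q_F$, this series converges absolutely to $\mathfrak S$. Every omitted term has $q=\operatorname{lcm}_F(q_F)>Q$. So the omitted terms contribute $\ll\sum_{q>Q}\tau(q)^{O(1)}q^{-2}\ll Q^{-1/2}$.
\end{proof}

\end{document}
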